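\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\be}{\beta_{\rm eff}}
\newcommand{\HH}{\mathcal H}

\begin{document}
\title{The effective temperature of gradient flow in pure spherical spin glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the gradient flow of the pure $p$-spin spherical Hamiltonian, $p\ge3$, from a uniform starting point, as $N\to\infty$ and then for large times. We prove the modified fluctuation--dissipation relation predicted by Cugliandolo and Kurchan in 1993: the response, viewed as a measure on the values of the correlation, converges to an atom at $1$ plus the constant density $(p-2)/\sqrt{p(p-1)}$. This density is the inverse effective temperature, and it equals the slope of the complexity at the threshold energy. We also prove their multiplicative triangle relation for the times that carry the response. Both results come from a geometric picture: every state of nearly threshold energy has a canonical line of ancestors, and the flow responds only to the moments at which it visited this line.
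\end{abstract}
\maketitle

\section{Introduction}

Fix $p\ge3$. The pure $p$-spin spherical Hamiltonian is
\[
H_N(\sigma)=N^{-(p-1)/2}\sum_{i_1,\dots,i_p=1}^N J_{i_1,\dots,i_p}\sigma_{i_1}\cdots\sigma_{i_p},\qquad \sigma\in\mathbb S^{N-1}=\{\sigma:|\sigma|=\sqrt N\},
\]
with independent standard normal couplings. Its covariance is $N\xi(\sigma\cdot\sigma'/N)$, where $\xi(q)=q^p$. Throughout,
\[
\omega_p=\sqrt{p(p-1)},\qquad E_\infty=\frac{2\omega_p}{p},\qquad \be=\frac{p-2}{\omega_p}.
\]

At low temperature the Gibbs measure lives on bands around the deepest minima of $H_N$ \cite{S17}. Dynamics started at random does not find these minima on time scales independent of $N$. Cugliandolo and Kurchan \cite{CK93} predicted that it drifts forever among states near the threshold level $-NE_\infty$, and that this slow motion satisfies the fluctuation--dissipation theorem at a temperature \emph{different} from that of the bath. Their prediction is the origin of the notion of an effective temperature for glasses \cite{CKP}. In this paper we prove it when the bath temperature is zero.

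Let $\sigma_0$ be uniform on $\mathbb S^{N-1}$ and independent of $H_N$. The gradient flow and its linearization are given by
\[
\dot\sigma_s=F(\sigma_s),\qquad \partial_s\mathbf J(s,t)=DF(\sigma_s)\mathbf J(s,t),\qquad \mathbf J(t,t)=\mathbf I,
\]
where $F(\sigma)=-\nabla H_N(\sigma)+N^{-1}(\sigma\cdot\nabla H_N(\sigma))\sigma$. The correlation and the response are
\[
C_N(s,t)=N^{-1}\sigma_s\cdot\sigma_t,\qquad R_N(s,t)=N^{-1}\operatorname{tr}\mathbf J(s,t).
\]
Thus $R_N(s,t)$ is the average displacement of a spin at time $s$ per unit kick received at time $t$. As $N\to\infty$ these functions have deterministic limits $C\in[0,1]$ and $R\ge0$; see Section \ref{sec:limit}.

In equilibrium at temperature $T$ one has $R(s,t)=T^{-1}\partial_tC(s,t)$. In other words, the image of the measure $R(s,u)\,du$ under $u\mapsto C(s,u)$ has density $1/T$. As in \cite{FMPP}, we use the same image measure out of equilibrium. Set
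\[
\rho_s(du)=R(s,u)\mathbf 1_{[0,s]}(u)\,du,\qquad \nu_s(A)=\rho_s\{u:C(s,u)\in A\}.
\]

\begin{thm}[Effective temperature]\label{thm:main}
As $s\to\infty$, the measures $\nu_s$ converge weakly on $[0,1]$ to
\begin{equation}\label{eq:nu}
\nu(dc)=\omega_p^{-1}\delta_1(dc)+\be\,dc .
\end{equation}
That is, for every continuous $f:[-1,1]\to\mathbb R$, with the inner limit in probability,
\[
\lim_{s\to\infty}\lim_{N\to\infty}\int_0^s f(C_N(s,u))R_N(s,u)\,du=\frac{f(1)}{\omega_p}+\be\int_0^1f(c)\,dc .
\]
\end{thm}

The atom is the response of the fast modes. The constant density says that the slow modes respond as if they were in equilibrium at temperature $1/\be$, although the flow has no noise. Taking $f=1$ shows that the total susceptibility tends to $E_\infty/2$.

The value of $\be$ is a feature of the static landscape. Let $\Theta_p$ be the exponential growth rate of the mean number of critical points, computed in \cite{ABC}, and let $-NE_0$ be the ground state energy. The slope $\Theta_p'(-E_0)$ is the exponent of the Poisson process of the deepest minima \cite{SZ}, and it enters the weights of the pure states in \cite{S17}. Differentiating the formula for $\Theta_p$ at the threshold instead gives
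\[
\Theta_p'(-E_\infty)=E_\infty-\sqrt{p/(p-1)}=\be .
\]
So Theorem \ref{thm:main} also confirms, in this model, that the inverse effective temperature is the slope of the complexity \cite{Mon,FV}.

\subsection*{The parametric plot}
In simulations one usually plots the integrated response against $C(s,t)$. Let $\underline C(s,t)$ be the minimum of $C(s,\cdot)$ on $[t,s]$ and $\overline C(s,t)$ its maximum on $[0,t]$.

\begin{cor}\label{cor:plot}
Fix $\delta>0$. As $s\to\infty$, uniformly over $t\le s$ with $\overline C(s,t)\le1-\delta$,
\[
\omega_p^{-1}+\be\big(1-\overline C(s,t)\big)-o(1)\le\int_t^sR(s,u)\,du\le\omega_p^{-1}+\be\big(1-\underline C(s,t)\big)+o(1).
\]
\end{cor}

If $C(s,\cdot)$ is increasing, as is expected, the two bounds coincide and give the straight line of \cite{CK93}.

\subsection*{The triangle relation}
The second prediction of \cite{CK93} is that in the aging regime the correlation has the form $C(v,u)\approx \mathfrak h(u)/\mathfrak h(v)$ for $u\le v$ and some function $\mathfrak h$. Correlations should therefore multiply along the trajectory. We prove this for times sampled from the response.

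\begin{thm}[Triangle relation]\label{thm:tri}
For every continuous $f:[0,1]^3\to\mathbb R$,
\[
\lim_{s\to\infty}\iint f\big(C(s,u),C(s,v),C(u,v)\big)\rho_s(du)\rho_s(dv)=\iint f\Big(c,c',\frac{c\wedge c'}{c\vee c'}\Big)\nu(dc)\nu(dc').
\]
\end{thm}

Hence, for $\rho_s$-typical times with $C(s,u)\le C(s,v)$, we have $C(s,u)\approx C(s,v)C(v,u)$.

The theorems assume no monotonicity or scaling ansatz. Two parts of the full prediction are not proved here: the case of a positive bath temperature, and the monotonicity of $C(s,\cdot)$.

\subsection*{Structure of the paper}
Section \ref{sec:earlier} reviews earlier work and recalls the limiting equations. Section \ref{sec:outline} outlines the proof. In Section \ref{sec:rep} we realize the limiting dynamics as a gradient flow in a Hilbert space. Section \ref{sec:near} describes the vectors of nearly optimal energy in that space, and Section \ref{sec:length} bounds the length of the trajectory. Section \ref{sec:resp} combines the two to locate the response. The main results are proved in Section \ref{sec:proofs}, and Section \ref{sec:concl} contains concluding remarks.

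\section{Earlier and related works}\label{sec:earlier}

\subsection{Long-time behavior}
The limiting equations for $(C,R)$ are due to Crisanti, Horner and Sommers \cite{CHS} and to Cugliandolo and Kurchan \cite{CK93}. The long-time solution of \cite{CK93} rests on an ansatz, which is supported by numerical integration \cite{FMZ,L26a}. For mixed models the same ansatz appears to fail \cite{FFR,L26b}.

On the rigorous side, Ben Arous, Dembo and Guionnet proved aging for $p=2$ \cite{BDG01}, where the model is explicitly solvable. For $p\ge3$, Dembo, Guionnet and Mazza \cite{DGM} proved the equilibrium fluctuation--dissipation relation at sufficiently high temperature. Dembo and Subag \cite{DS} treated Gibbs distributed initial conditions. Ben Arous, Gheissari and Jagannath \cite{BGJ} gave non-sharp bounds on the energy. The closest result is that of Sellke \cite{Sel}, who showed that the energy of Langevin dynamics at large times tends to the threshold as the temperature tends to $0$. These works do not determine the response in the aging regime for $p\ge3$, and we know of no earlier proof of a relation such as \eqref{eq:nu}.

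Several of our tools have precedents. Expansions of iterative algorithms over trees appear in \cite{BLM,JP}. The bound $h\le E_\infty$ of Section \ref{sec:near} is a version of the optimality of incremental message passing \cite{AMS} and of the hardness theorem of Huang and Sellke \cite{HS}. Our lines of ancestors correspond to the paths with orthogonal increments built by Subag \cite{S21}. The growth of $R$ when $C$ is prescribed was studied by Guionnet and Mazza \cite{GM}. The idea that unstable directions drive aging is due to Kurchan and Laloux \cite{KL}.

\subsection{The limiting equations}\label{sec:limit}
For $T\ge0$ consider the following system, for $s\ge t\ge0$, with $C$ symmetric and $C(t,t)=R(t,t)=1$:
\begin{align}
\partial_sR(s,t)&=-\mu(s)R(s,t)+\int_t^s\xi''(C(s,u))R(s,u)R(u,t)\,du,\label{eq:R}\\
\partial_sC(s,t)&=-\mu(s)C(s,t)+\int_0^s\xi''(C(s,u))R(s,u)C(u,t)\,du+\int_0^t\xi'(C(s,u))R(t,u)\,du,\label{eq:C}\\
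\mu(s)&=T+pE(s),\qquad E(s)=\int_0^s\xi'(C(s,u))R(s,u)\,du.\label{eq:mu}
\end{align}
The function $E(s)$ represents $-H_N(\sigma_s)/N$. Let $\sigma^T$ be the Langevin dynamics started at $\sigma_0$,
\[
d\sigma^T=F(\sigma^T)\,dt-T(1-1/N)\sigma^Tdt+\sqrt{2T}\,P^\perp_{\sigma^T}dB,
\]
where $B$ is a standard Brownian motion and $P^\perp_\sigma$ projects onto $\sigma^\perp$. After a linear change of time, the following is the content of \cite{BDG06}, of \cite[Proposition 1.1 and Section 3.1]{DGM}, and of the transfer to the exact sphere in \cite{Sel}.

\begin{thm}\label{thm:ck}
For $T>0$, the system \eqref{eq:R}--\eqref{eq:mu} has a unique continuous solution $(C_T,R_T)$. It satisfies $0\le C_T\le1$ and $0\le R_T(s,t)\le e^{2\omega_p(s-t)}$. For $s\ge t$, in probability as $N\to\infty$,
\[
\frac{\sigma^T_s\cdot\sigma^T_t}{N}\to C_T(s,t),\qquad \frac{\sigma^T_s\cdot B_t}{N\sqrt{2T}}\to\int_0^tR_T(s,u)\,du .
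\]
\end{thm}

Below, $K$ denotes constants that depend only on $p$ and on any displayed subscripts.

\begin{lem}\label{lem:zero}
As $T\downarrow0$, $(C_T,R_T)$ converges locally uniformly to a solution $(C,R)$ of the system with $T=0$. For continuous $f$ and fixed $s$, $\int_0^sf(C_N(s,u))R_N(s,u)\,du\to\int f\,d\nu_s$ in probability.
\end{lem}

\begin{proof}
The Gronwall argument for uniqueness in \cite[Section 2]{DGM} uses only the bounds of Theorem \ref{thm:ck}. Applied to two temperatures, it shows that $(C_T,R_T)$ is locally uniformly Cauchy as $T\downarrow0$. This gives the first claim.

With probability tending to $1$ we have $\|DF\|\le K$ and $\|D^2F\|\le K/\sqrt N$ on the ball of radius $\sqrt N$ \cite[Proposition 2.3]{HS}. Condition on such an $H_N$ and on $\sigma_0$. By It\^o's formula and Gronwall's inequality, $\mathbb E|\sigma^T_s-\sigma_s|^4\le K_sT^2N^2$. Expanding $F$ around $\sigma_s$ then gives
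\[
\sigma^T_s-\sigma_s=\sqrt{2T}\int_0^s\mathbf J(s,u)\,dB_u+\mathrm{err},\qquad \mathbb E|\mathrm{err}|^2\le K_s(T^2N+T).
\]
The conditional mean of $\sigma^T_s\cdot B_t/(N\sqrt{2T})$ is therefore $\int_0^tR_N(s,u)\,du+O(\sqrt T+N^{-1/2})$. Letting $N\to\infty$ and then $T\downarrow0$, we get $C_N\to C$ and $\int_0^tR_N\to\int_0^tR$ in probability. The second claim follows, since $R_N$ is bounded and $C_N$ is Lipschitz on $[0,s]^2$, uniformly in $N$.
\end{proof}

From now on $T=0$, and we work only with $(C,R)$. By \eqref{eq:R}, $R(s,t)\ge\exp(-\int_t^s\mu)>0$.

\section{Outline of the proof of Theorem \ref{thm:main}}\label{sec:outline}

\subsection*{A deterministic landscape}
We construct a Hilbert space indexed by trees, a polynomial map $\eta$ on it, and a curve $x(s)$ whose inner products are $C(s,t)$. The curve is the gradient ascent of $h(y)=\ip{y}{\eta(y)}$ on the unit sphere. Up to one coordinate it satisfies $x(s)=\int\eta(x(u))\rho_s(du)$.

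\subsection*{Ancestors}
Truncating a unit vector $y$ at a given height of the trees and normalizing gives an \emph{ancestor} of $y$. The deficit $\eps=E_\infty-h(y)$ dominates a sum of squares. When it is small, the sum of squares says that $y$ is close to the integral of $\eta$ over its own ancestors against the measure \eqref{eq:nu}. So for $y=x(s)$ we have two positive measures, $\rho_s$ on the trajectory and $\nu$ on the ancestors, which give nearly the same integral of $\eta$.

\subsection*{Side branches}
This does not yet identify the two measures. Mass on an ancestor can be imitated by mass spread over $m$ side branches leaving from it, at the price of a squared error of order $1/m$. The squared error available is of order $\eps$. We must therefore show that the trajectory visits far fewer than $1/\eps$ distinguishable points.

\subsection*{Length}
If the flow stood nearly still while $\eps>0$, then \eqref{eq:R} would force the response to grow exponentially, contradicting \eqref{eq:mu}. Quantifying this gives $\eps(s)\le Ks^{-4/9}$, and so the length of the trajectory up to time $s$ is at most $Ks^{5/18}$. The product of the two bounds tends to $0$. The response therefore sits on the ancestors, where a one-parameter family of test vectors determines it.

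\section{A Hilbert space representation}\label{sec:rep}

Let $\mathcal T$ be the set of finite rooted plane trees in which each vertex has $0$ or $p-1$ children, and let $\HH=\ell^2(\mathcal T)$. We write $y^\tau$ for the coordinates of $y$. The tree with one vertex has height $0$, and we call its basis vector $e$. Any other tree has the form $[\tau_1,\dots,\tau_{p-1}]$, obtained by joining $p-1$ trees to a new root. Define $\eta(y)\perp e$ and $h(y)$ by
\[
\eta(y)^{[\tau_1,\dots,\tau_{p-1}]}=\sqrt p\,y^{\tau_1}\cdots y^{\tau_{p-1}},\qquad h(y)=\ip{y}{\eta(y)} .
\]
Let $y_k$ be the projection of $y$ onto the trees of height at most $k$, with $y_{-1}=0$ and $y_\infty=y$. We refer to $k$ as a \emph{level}. The map $\eta$ is a continuous homogeneous polynomial, and it is increasing on vectors with nonnegative coordinates. Directly from the definition,
\begin{equation}\label{eq:eta}
\ip{\eta(y)}{\eta(w)}=\xi'(\ip yw),\qquad \eta(y)_{k+1}=\eta(y_k).
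\end{equation}
Call $y$ \emph{admissible} if $|y|=1$, its coordinates are nonnegative, and $y_0\ne0$.

\begin{prop}\label{prop:rep}
There is a $C^1$ curve $x(s)$ of admissible vectors such that $\ip{x(s)}{x(t)}=C(s,t)$ and
\begin{equation}\label{eq:rep}
x(s)=R(s,0)e+\int\eta(x(u))\,\rho_s(du).
\end{equation}
Moreover, $h(x(s))=E(s)$ and $E'(s)=|\dot x(s)|^2$.
\end{prop}

\begin{proof}
For a kernel $Q$ put
\[
\Phi Q(s,t)=R(s,0)R(t,0)+\iint\xi'(Q(u,v))\,\rho_s(du)\rho_t(dv).
\]
We first show that $\Phi C=C$. By \eqref{eq:R} and Fubini's theorem, for all $s,t$,
\[
\partial_s\Phi C(s,t)=-\mu(s)\Phi C(s,t)+\int\xi''(C(s,u))\Phi C(u,t)\,\rho_s(du)+\int\xi'(C(s,v))\,\rho_t(dv).
\]
By symmetry, $\frac d{ds}\Phi C(s,s)$ is twice the right side at $t=s$. The kernel $C$ satisfies the same two linear relations, for $s\ge t$ by \eqref{eq:C} and on the diagonal by \eqref{eq:mu}. Both kernels equal $1$ at $(0,0)$. Hence $D(s)=\max_{[0,s]^2}|\Phi C-C|$ satisfies $D(s)\le K_{s_0}\int_0^sD$ for $s\le s_0$, and so $D=0$.

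Now define the coordinates of $x(s)$ by \eqref{eq:rep}, by induction on the height. They are nonnegative. By \eqref{eq:eta}, the kernels $Q_k(s,t)=\ip{x(s)_k}{x(t)_k}$ satisfy $Q_{-1}=0$ and $Q_{k+1}=\Phi Q_k$. Since $\Phi$ is monotone on nonnegative kernels, $Q_k$ increases to a fixed point $Q\le C$. Then
\[
0\le(C-Q)(s,t)\le\xi''(1)\iint(C-Q)\,d\rho_s\,d\rho_t ,
\]
and iterating this Volterra inequality gives $Q=C$. So $x(s)$ is admissible and continuous in $s$.

Pairing \eqref{eq:rep} with $\eta(x(s))$ gives $h(x(s))=E(s)$. Pairing it with the derivative of $\eta$ at $x(s)$ and using \eqref{eq:eta} gives
\[
\nabla h(x(s))=\eta(x(s))+\int\xi''(C(s,u))\,x(u)\,\rho_s(du).
\]
Differentiating \eqref{eq:rep} with the help of \eqref{eq:R}, we find $\dot x=\nabla h(x)-\mu x$. Since $\dot x\perp x$, it follows that $E'=\ip{\nabla h(x)}{\dot x}=|\dot x|^2$.
\end{proof}

\section{Vectors of nearly optimal energy}\label{sec:near}

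Let $\omega(q)=\sqrt{\xi''(q)}=\omega_pq^{(p-2)/2}$, so that $\int_0^1\omega=E_\infty$. For an admissible $y$ and $k\ge0$ put
\[
q_k=|y_k|^2,\qquad d_k=y_k-y_{k-1},\qquad z_k=\eta(y_k)-\eta(y_{k-1}),\qquad r_k=d_{k+1}-\frac{z_k}{\omega(q_k)},
\]
and set $q_{-1}=0$. By \eqref{eq:eta}, $z_k$ is the part of $\eta(y)$ at height exactly $k+1$. In particular its coordinates are nonnegative, the vectors $r_k$ are orthogonal, and
\begin{equation}\label{eq:z}
|z_k|^2=\int_{q_{k-1}}^{q_k}\omega^2\le\omega(q_k)^2|d_k|^2 .
\end{equation}

\begin{lem}\label{lem:def}
Let $y$ be admissible and $\eps=E_\infty-h(y)$. Then $\eps\ge0$, and for every $k\ge0$,
\begin{equation}\label{eq:def}
\sum_{j\ge k}|r_j|^2\le\frac{K\eps}{|y_k|^{p-2}},\qquad |y_k|^{p/2}-|y_{k-1}|^{p/2}\le K\sqrt\eps,\qquad |d_k|^2\le\frac{K\sqrt\eps}{|y_k|^{p-2}} .
\end{equation}
\end{lem}

\begin{proof}
We have $h(y)=\sum_{k\ge0}\ip{d_{k+1}}{z_k}$ and
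\[
2\ip{d_{k+1}}{z_k}=\omega(q_k)(q_{k+1}-q_k)+\frac{|z_k|^2}{\omega(q_k)}-\omega(q_k)|r_k|^2 .
\]
By \eqref{eq:z}, the middle term is at most $\int_{q_{k-1}}^{q_k}\omega$. Summing over $k$ and using $\omega(0)=0$,
\[
2\eps\ge\sum_{k\ge0}\int_{q_{k-1}}^{q_k}\big(\omega(q)-\omega(q_{k-1})\big)\,dq+\sum_{k\ge0}\omega(q_k)|r_k|^2 .
\]
This gives $\eps\ge0$ and the first bound.

Next, $\int_a^b(\omega(q)-\omega(a))\,dq\ge K^{-1}(b^{p/4}-a^{p/4})^2$ for $0\le a\le b$. Indeed, by homogeneity we may take $b=1$. The ratio of the integral to the square is then continuous and positive for $a\in[0,1)$, and it has a positive limit as $a\to1$. This gives the second bound. The third follows from it, because $1-t^2\le2(1-t^{p/2})$ for $t=|y_{k-1}|/|y_k|$, and $|y_k|\le1$.
\end{proof}

The second bound implies
\begin{equation}\label{eq:mesh}
\sup_k\big(|y_k|-|y_{k-1}|\big)\le K\eps^{1/p}.
\end{equation}
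For $c\in(0,1]$ let $\ell(c)$ be the first level with $|y_k|\ge c$, or $\infty$ if there is none. The \emph{ancestor} of $y$ at overlap $c$ is
\[
y^{[c]}=y_{\ell(c)}/|y_{\ell(c)}| .
\]
By \eqref{eq:mesh}, $|y_{\ell(c)}|\to c$ uniformly as $\eps\to0$. Since $\ip{y_j}{y_k}=|y_{j\wedge k}|^2$, we obtain
\begin{equation}\label{eq:anc}
\ip{y^{[c]}}{y^{[c']}}\to\frac{c\wedge c'}{c\vee c'}\qquad\text{as }\eps\to0,
\end{equation}
uniformly for $c,c'$ bounded away from $0$.

The next lemma says that once two such vectors stop being parallel, their further increments are nearly orthogonal. Given admissible $y,w$ and $\delta\in(0,1)$, call a finite level $k$ \emph{$\delta$-separating} if
\[
|w_k|\ge\delta\qquad\text{and}\qquad\ip{y_j}{w_j}\le(1-\delta)|y_j||w_j|\quad\text{for all }j\ge k .
\]

\begin{lem}\label{lem:sep}
Let $y,w$ be admissible with $h(y),h(w)\ge E_\infty-\eps$, and let $k$ be $\delta$-separating. Then
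\[
\ip y{w-w_k}^2\le K_\delta\,\eps\,|y_k|^{2-p}.
\]
\end{lem}

\begin{proof}
We use primes for the quantities attached to $w$. By \eqref{eq:eta} and the nonnegativity of the coordinates,
\[
\ip{z_j}{z'_j}=\xi'(\ip{y_j}{w_j})-\xi'(\ip{y_{j-1}}{w_{j-1}})\le\xi''(\ip{y_j}{w_j})\,\ip{d_j}{d'_j}.
\]
Also $\omega(q_j)\omega(q'_j)=\xi''(|y_j||w_j|)$. For $j\ge k$, the definition of $r_j,r_j'$ and \eqref{eq:z} therefore give
\[
\ip{d_{j+1}}{d'_{j+1}}\le(1-\delta)\ip{d_j}{d'_j}+|r_j||d'_{j+1}|+|d_j||r'_j| .
\]
Sum over $j\ge k$. With $S=\ip y{w-w_k}=\sum_{j>k}\ip{d_j}{d'_j}$, the Cauchy--Schwarz inequality yields
\[
\delta S\le|d_k||d'_k|+\Big(\sum_{j\ge k}|r_j|^2\Big)^{1/2}+\Big(\sum_{j\ge k}|r'_j|^2\Big)^{1/2}.
\]
By \eqref{eq:def} and $|w_k|\ge\delta$, each term on the right is at most $K_\delta\sqrt\eps\,|y_k|^{1-p/2}$.
\end{proof}

\section{The length of the trajectory}\label{sec:length}

Write $\eps(s)=E_\infty-E(s)$. By Proposition \ref{prop:rep} and Lemma \ref{lem:def}, this function is nonnegative and nonincreasing, and $\mu(s)=2\omega_p-p\,\eps(s)$. We split time into the blocks $I_0=[0,1)$ and $I_n=[2^{n-1},2^n)$, $n\ge1$.

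\begin{prop}\label{prop:len}
For all $n\ge0$,
\[
\sup_{u\in I_n}\eps(u)\le K2^{-4n/9},\qquad\int_{I_n}|\dot x(u)|\,du\le K2^{5n/18}.
\]
\end{prop}

\begin{proof}
Let $a=1/(p\omega_p)$. We claim that for all small $\theta>0$, with $L=\theta^{-9/8}$, and for all $t\geq0$,
\begin{equation}\label{eq:loj}
\eps(t+L)\ge\theta\quad\Longrightarrow\quad\eps(t)-\eps(t+L)\ge a\theta/L .
\end{equation}
Suppose that the implication fails. For $t\le u\le s\le t+L$ we then have
\[
1-C(s,u)=\tfrac12|x(s)-x(u)|^2\le\tfrac L2\int_t^{t+L}|\dot x|^2\le a\theta/2 .
\]
Put $\tilde\omega=\omega_p-\theta/2$. For small $\theta$, on this window,
\[
\xi''(C(s,u))\ge\tilde\omega^2,\qquad\mu(s)\le2\omega_p-3\theta=2\tilde\omega-2\theta .
\]
Let $g$ solve
\begin{equation}\label{eq:g}
g'(\tau)=-(2\tilde\omega-2\theta)g(\tau)+\tilde\omega^2\int_0^\tau g(\tau-v)g(v)\,dv,\qquad g(0)=1 .
\end{equation}
Write \eqref{eq:R} and \eqref{eq:g} in integral form by variation of constants. The Picard iterates for $g$, started at $0$, increase to $g$, and by induction they stay below $R$. So $0\le g(s-u)\le R(s,u)$ on the window. Since $C\ge1/2$ there, \eqref{eq:mu} gives $\int_0^Lg\le E_\infty/\xi'(1/2)$. Then \eqref{eq:g} gives $g(L)\le K$.

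Let $G=\int_0^Le^{-\theta\tau}g(\tau)\,d\tau$. Multiply \eqref{eq:g} by $e^{-\theta\tau}$ and integrate over $[0,L]$. The convolution term is at least $\tilde\omega^2G^2-Ke^{-\theta L}$, so
\[
(1-\tilde\omega G)^2+\theta G\le Ke^{-\theta L}=K\exp(-\theta^{-1/8}).
\]
As $\theta\to0$, the first term forces $G\to1/\omega_p$ and the second forces $G\to0$. This contradiction proves \eqref{eq:loj}.

By \eqref{eq:loj}, $\eps(\cdot)$ falls below a fixed small value in finite time. After that, it passes from $2\theta$ to $\theta$ in time at most $(1+L/a)L\le K\theta^{-9/4}$. Summing over dyadic $\theta$ gives the first bound. For the second, the Cauchy--Schwarz inequality and $E'=|\dot x|^2$ give $(\int_{I_n}|\dot x|)^2\le2^n\sup_{I_n}\eps$.
\end{proof}

\section{Locating the response}\label{sec:resp}

In this section $y=x(s)$, and for a time $u\le s$ we write $w=x(u)$. Note that $\eps(s)\le\eps(u)$. We start with some rough bounds.

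\begin{lem}\label{lem:rough}
For $\delta\in(0,1]$ and Borel $A\subset I_n$,
\begin{equation}\label{eq:pairs}
\rho_s\otimes\rho_s\{(u,v)\in A^2:|x(u)-x(v)|\le\delta\}\ge K_\delta^{-1}2^{-5n/18}\rho_s(A)^2 .
\end{equation}
Moreover, $\rho_s(I_n)\le K2^{5n/36}$, and for every fixed $t$, $\rho_s([0,t])\to0$ as $s\to\infty$.
\end{lem}

\begin{proof}
By Proposition \ref{prop:len}, $I_n$ splits into at most $K_\delta2^{5n/18}$ intervals on each of which $x$ has diameter at most $\delta$. The Cauchy--Schwarz inequality gives \eqref{eq:pairs}.

All terms in \eqref{eq:rep} have nonnegative coordinates, so
\[
1\ge\Big|\int_{I_n}\eta(x(u))\,\rho_s(du)\Big|^2=\iint_{I_n^2}\xi'(C(u,v))\,\rho_s(du)\rho_s(dv).
\]
Applying \eqref{eq:pairs} with $\delta=1$, for which $C(u,v)\ge1/2$, gives the bound on $\rho_s(I_n)$.

Finally, the coordinate of $y$ on the tree of height $1$ equals $\sqrt p\int R(u,0)^{p-1}\rho_s(du)$. It tends to $0$ by \eqref{eq:mesh}, while $R(u,0)\ge e^{-2\omega_pu}$.
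\end{proof}

\subsection{Side branches}
The following is the main estimate.

\begin{lem}\label{lem:side}
Let $c,\delta\in(0,1)$ and let $A\subset I_n\cap[0,s]$ be Borel. Suppose that to each $u\in A$ we can assign, measurably, a $\delta$-separating level $k=k(u)$ with $|y_k|\ge c$ and $|w-w_k|\ge\delta$. Then
\[
c^{p-2}\rho_s(A)\le K_\delta\big(2^{-n/6}c^{2-p}+2^{-n/12}\big).
\]
\end{lem}

\begin{proof}
Put $m=\rho_s(A)$ and $w^\sharp(u)=x(u)-x(u)_{k(u)}$. Define
\[
Z=\int_A\eta(w^\sharp(u))\,\rho_s(du),\qquad Y=\int_A\eta(x(v))\,\rho_s(dv),\qquad \Lambda=\ip yZ .
\]
By \eqref{eq:rep}, $y\ge Y\ge Z\ge0$ coordinatewise. Hence $\Lambda\ge\ip YZ\ge|Z|^2$.

If $|x(u)-x(v)|\le\delta/2$, then $\ip{x(v)}{w^\sharp(u)}\ge|w^\sharp(u)|(|w^\sharp(u)|-\delta/2)\ge\delta^2/2$. So by \eqref{eq:eta} and \eqref{eq:pairs},
\begin{equation}\label{eq:low}
\Lambda\ge\ip YZ=\iint_{A^2}\xi'\big(\ip{x(v)}{w^\sharp(u)}\big)\rho_s(du)\rho_s(dv)\ge K_\delta^{-1}2^{-5n/18}m^2 .
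\end{equation}

For an upper bound, note that $\eta(w^\sharp(u))$ lives at heights greater than $k(u)+1$. Thus $Z$ is orthogonal to $y_{\ell(c)}$, and
\[
\Lambda=\sum_{j\ge\ell(c)}\Big(\frac{\ip{z_j}Z}{\omega(q_j)}+\ip{r_j}Z\Big)\le\frac{\ip{\eta(y)}Z}{\omega(c^2)}+|Z|\big(K\eps(s)c^{2-p}\big)^{1/2}.
\]
Here we used $\ip{z_j}Z\ge0$ and \eqref{eq:def}. Since $p\ge3$, we have $\xi'(t)\le pt^2$ on $[0,1]$. Lemma \ref{lem:sep} and Proposition \ref{prop:len} then give
\[
\ip{\eta(y)}Z=\int_A\xi'\big(\ip y{w^\sharp(u)}\big)\rho_s(du)\le K_\delta\,m\,2^{-4n/9}c^{2-p}.
\]
Using $|Z|\le\sqrt\Lambda$, we obtain $\Lambda\le K_\delta2^{-4n/9}(mc^{4-2p}+c^{2-p})$. Together with \eqref{eq:low}, this says that $M=c^{p-2}m$ satisfies
\[
M^2\le K_\delta2^{-n/6}(Mc^{2-p}+1),
\]
which implies the claim.
\end{proof}

\subsection{Concentration on the ancestors}

\begin{prop}\label{prop:line}
For all $a,\gamma>0$,
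\[
\lim_{s\to\infty}\rho_s\big\{u:\ C(s,u)\ge a,\ \ |x(u)-x(s)^{[C(s,u)]}|\ge\gamma\big\}=0 .
\]
\end{prop}

\begin{proof}
Fix $\delta<a/2$ and let $D_j=|y_j||w_j|-\ip{y_j}{w_j}$. This sequence is nondecreasing, because $|y_{j+1}||w_{j+1}|\ge|y_j||w_j|+|d_{j+1}||d'_{j+1}|$. Let $k=k(u)$ be the first level with $D_k>\delta$, or $\infty$ if there is none. If $k$ is finite, then it is $\delta$-separating and $|y_k|\ge\delta$.

Let $O_s$ be the set of $u\le s$ with $k<\infty$ and $|w-w_k|\ge\delta$. Lemma \ref{lem:side} with $c=\delta$ gives $\rho_s(O_s\cap I_n)\le K_\delta2^{-n/12}$. Each block has vanishing mass by Lemma \ref{lem:rough}, so $\rho_s(O_s)\to0$.

By \eqref{eq:mesh} and Proposition \ref{prop:len}, there is $u_0$ such that for $s\ge u\ge u_0$ all increments of $|y_j|$ and $|w_j|$ are at most $\delta/2$. The times before $u_0$ have vanishing mass. Take $u\ge u_0$ outside $O_s$ with $c=C(s,u)\ge a$. Then $|w-w_k|\le\delta$ and $D_k\le2\delta$, and this includes the case $k=\infty$. Therefore
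\[
c-\delta\le\ip{y_k}w\le c,\qquad|y_k|-3\delta\le\ip{y_k}w\le|y_k| .
\]
It follows that $\big||y_k|-c\big|\le3\delta$ and $\ip w{y_k/|y_k|}\ge1-6\delta/a$.

The inner product of $y_k/|y_k|$ with $y^{[c]}$ is the ratio of the smaller to the larger of $|y_k|$ and $|y_{\ell(c)}|$. The latter lies in $[c,c+\delta]$, so the ratio is at least $1-K\delta/a$. Hence $|w-y^{[c]}|^2\le K\delta/a$, which is less than $\gamma^2$ when $\delta$ is small.
\end{proof}

\subsection{Small correlations}

\begin{lem}\label{lem:tight}
For $b\in(0,1/16]$,
\[
\limsup_{s\to\infty}\int_{[0,b]}c^{p-2}\,\nu_s(dc)\le Kb^{p-1}.
\]
\end{lem}

\begin{proof}
Fix a large $n_0$. The blocks $I_n$ with $n<n_0$ contribute $o(1)$ as $s\to\infty$. For $n\ge n_0$ define $c_n$ by $c_n^{p-2}=2^{-n/7}$. By Lemma \ref{lem:rough}, the times $u\in I_n$ with $C(s,u)\le c_n$ contribute at most $K2^{5n/36-n/7}=K2^{-n/252}$.

Each remaining $u\in I_n$ has $C(s,u)\in(c,2c]$ for a dyadic number $c\in[c_n/2,b]$. There are at most $Kn$ such numbers. Since $p/(p-2)\le3$, each of them satisfies
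\begin{equation}\label{eq:scale}
\eps(s)\le\eps(u)\le K2^{-4n/9}\le K2^{-n/63}c^p .
\end{equation}
Let $\ell=\ell(8c)$, and let $k$ be the first level $k\ge\ell$ with $|w_k|\ge1/2$. For $j\ge k$ we have $\ip{y_j}{w_j}\le2c\le\frac12|y_j||w_j|$. So $k$ is $\frac12$-separating. We distinguish two cases.

\emph{Case $k>\ell$.} Here $|w_{k-1}|<1/2$, so $|w-w_k|\ge1/2$ by \eqref{eq:mesh} if $n_0$ is large. By Lemma \ref{lem:side}, for given $n$ and $c$ these times contribute at most $K(2^{-n/6+n/7}+2^{-n/12})\le K2^{-n/42}$.

\emph{Case $k=\ell$.} By Lemma \ref{lem:sep} and \eqref{eq:scale}, $\ip y{w-w_\ell}\le c/2$ if $n_0$ is large. Hence $\ip w{y_\ell}\ge c/2$. Let $A_c$ be the set of all such times for the given $c$, over all $n\ge n_0$. Pairing \eqref{eq:rep} with $\eta(y_\ell)$ gives
\[
\xi'(c/2)\,\rho_s(A_c)\le\ip y{\eta(y_\ell)}\le\sqrt p\,|y_{\ell+1}|^p .
\]
If $A_c$ is nonempty, then \eqref{eq:scale}, \eqref{eq:def} and $|y_{\ell-1}|<8c$ give $|y_{\ell+1}|\le Kc$. So $\rho_s(A_c)\le Kc$, and summing over dyadic $c\le b$, these times contribute at most $Kb^{p-1}$.

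The upper limit is thus at most $Kb^{p-1}+K\sum_{n\ge n_0}(2^{-n/252}+n2^{-n/42})$. Now let $n_0\to\infty$.
\end{proof}

\section{Proofs of Theorem \ref{thm:main}, Corollary \ref{cor:plot} and Theorem \ref{thm:tri}}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:main}}
By Lemma \ref{lem:zero}, it suffices to prove that $\nu_s\to\nu$ weakly. We first show vague convergence on $(0,1]$, and then convergence of the total mass.

\subsubsection*{Vague convergence}
Since $\int\xi'\,d\nu_s=E(s)\le E_\infty$, the measures $\nu_s$ are uniformly bounded on compact subsets of $(0,1]$. Fix $a\in(0,1)$, and let $y=x(s)$ and $\ell=\ell(a)$. Pairing \eqref{eq:rep} with $\eta(y)-\eta(y_\ell)$ gives
\begin{equation}\label{eq:test}
\sum_{j>\ell}\ip{d_{j+1}}{z_j}=\int\big[\xi'(C(s,u))-\xi'(\ip{x(u)}{y_\ell})\big]\rho_s(du).
\end{equation}
The left side equals $\sum_{j>\ell}|z_j|^2/\omega(q_j)+\sum_{j>\ell}\ip{r_j}{z_j}$. The second sum tends to $0$ by \eqref{eq:def}. By \eqref{eq:z} and \eqref{eq:mesh}, the first tends to $\int_{a^2}^1\omega=E_\infty(1-a^p)$.

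The integrand on the right of \eqref{eq:test} lies between $0$ and $\xi'(C(s,u))$. By Lemma \ref{lem:tight}, the times with $C(s,u)\le b$ contribute at most $Kb^p+o(1)$. The other times have bounded mass. For them, Proposition \ref{prop:line} lets us replace $x(u)$ by $y^{[c]}$, where $c=C(s,u)$, and \eqref{eq:anc} gives $\ip{y^{[c]}}{y_\ell}\to(c\wedge a)^2/c$. Letting $b\to0$, we find that every vague limit point $\nu'$ satisfies
\begin{equation}\label{eq:mom}
\int_{(0,1]}\big(\xi'(c)-\xi'(a^2/c)\big)_+\,\nu'(dc)=E_\infty(1-a^p),\qquad0<a<1 .
\end{equation}

With $\lambda=a^{2(p-1)}$, the integrand is $p\,c^{1-p}(c^{2(p-1)}-\lambda)_+$, which vanishes for $\lambda\ge1$. Taking two distributional derivatives in $\lambda\in(0,\infty)$ shows that \eqref{eq:mom} has at most one solution. For $\nu'=\nu$, the left side equals
\[
\frac p{\omega_p}\Big[1-a^{2p-2}+\frac{p-2}p(1-a^p)-a^{2p-2}(a^{2-p}-1)\Big]=\frac{2p-2}{\omega_p}(1-a^p)=E_\infty(1-a^p).
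\]
So $\nu_s\to\nu$ vaguely on $(0,1]$.

\subsubsection*{Total mass}
Let $X(s)=\nu_s([0,1])$. Vague convergence gives $\liminf X\ge\nu([0,1])=(p-1)/\omega_p$. It remains to prove the matching upper bound. Integrating \eqref{eq:R} in $t$,
\begin{equation}\label{eq:X}
X'(s)=1-\mu(s)X(s)+\int\xi''(C(s,u))X(u)\,\rho_s(du).
\end{equation}
We have $\mu(s)\to2\omega_p$. By vague convergence and Lemma \ref{lem:tight},
\[
\int\xi''\,d\nu_s\to\int\xi''\,d\nu=2\omega_p-\frac{\omega_p}{p-1}=:\kappa .
\]
At a time $s$ where $X$ attains its running maximum, \eqref{eq:X} gives
\[
0\le1-\Big(\frac{\omega_p}{p-1}-o(1)\Big)X(s).
\]
Hence $X$ is bounded. Let $\bar X=\limsup X$. Bounded time intervals have vanishing $\rho_s$-mass, so \eqref{eq:X} yields $X'\le1-2\omega_pX+\kappa\bar X+o(1)$. Therefore $2\omega_p\bar X\le1+\kappa\bar X$, which is $\bar X\le(p-1)/\omega_p$. \qed

\subsection{Proof of Corollary \ref{cor:plot}}
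Among times $u\in[0,s]$ we have
\[
\{u:C(s,u)>\overline C(s,t)\}\subset[t,s]\subset\{u:C(s,u)\ge\underline C(s,t)\},
\]
and $\underline C(s,t)\le\overline C(s,t)\le1-\delta$. The measure $\nu$ has no atoms in $[0,1)$. So by Theorem \ref{thm:main}, both $\nu_s((c,1])$ and $\nu_s([c,1])$ converge to $\omega_p^{-1}+\be(1-c)$, uniformly in $c\in[0,1-\delta]$. \qed

\subsection{Proof of Theorem \ref{thm:tri}}
By Theorem \ref{thm:main}, the measures $\rho_s$ are bounded, and for small $a$ and large $s$ the times with $C(s,u)<a$ have mass at most $Ka$. For the other times, put $c=C(s,u)$ and $c'=C(s,v)$. By Proposition \ref{prop:line}, outside a set of vanishing $\rho_s\otimes\rho_s$-measure,
\[
C(u,v)=\ip{x(u)}{x(v)}=\ip{x(s)^{[c]}}{x(s)^{[c']}}+o(1).
\]
By \eqref{eq:anc}, this equals $(c\wedge c')/(c\vee c')+o(1)$. Since $\nu_s\otimes\nu_s\to\nu\otimes\nu$ weakly, the theorem follows on letting $a\to0$. \qed

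\section{Concluding remarks}\label{sec:concl}

\subsection*{Positive temperature}
Below the dynamical transition, \cite{CK93} predicts that $\nu_s$ tends to the measure with density $1/T$ above a plateau value $q$ and density $(p-2)(1-q)/(qT)$ below it. As $T\to0$ this measure converges to \eqref{eq:nu}. Our argument compares the deficit with the number of distinguishable states visited, and we controlled both through the identity $E'=|\dot x|^2$. That identity is lost for $T>0$, and we do not have a substitute of sufficient strength.

\subsection*{Monotonicity}
Proposition \ref{prop:line} shows that excursions into side branches carry no response in the limit. It does not show that they never occur. A proof that $C(s,\cdot)$ is asymptotically increasing would close the gap between the two bounds of Corollary \ref{cor:plot}.

\subsection*{Mixed models}
Purity entered through two identities. The first is $\mu=pE$, which turns an energy deficit into an instability in Section \ref{sec:length}. The second is $\omega(q)\omega(q')=\xi''(\sqrt{qq'})$, used in Lemma \ref{lem:sep}. Both fail for mixtures, where the long-time behavior is expected to be different \cite{FFR,L26b}.

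\end{document}
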